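\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Auteq}{\mathrm{Auteq}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathfrak{T}}

\numberwithin{equation}{section}

\title[Right-angled Artin group actions]{Right-angled Artin group actions on derived categories\\ of Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

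\begin{quote}
{\small
{\bf Abstract.} We prove that every countable right-angled Artin group acts faithfully on the derived category of every complex projective Calabi-Yau threefold. The generators can be taken to be squares of spherical twists, and there is also a faithful action which is trivial on the Grothendieck group. In particular, the self-equivalence group of such a threefold is never linear.

The spherical objects come from line bundles on Noether-Lefschetz surfaces, whose restrictions to curves are shown to be dense in the Jacobians. Faithfulness follows from a categorical form of Tits' conjecture on the squares of Artin generators.}
\end{quote}

\section{Introduction}

\subsection{Self-equivalences of Calabi-Yau threefolds}

Throughout, $X$ is a smooth connected complex projective threefold with $\omega_X \cong \O_X$ and $H^1(X,\O_X) = 0$. We write $D^b(X)$ for its bounded derived category of coherent sheaves, and ask which groups can act on it faithfully; that is, what the subgroups of the group $\Auteq(D^b(X))$ of exact self-equivalences are.

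The basic source of self-equivalences is a construction of Seidel and Thomas \cite{st}. Put $\Hom^r(E,F) = \Hom(E,F[r])$. An object $E$ is {\em spherical} if $\Hom^*(E,E) \cong H^*(S^3;\C)$. It then has a twist functor $T_E \in \Auteq(D^b(X))$, with exact triangles
\begin{equation} \label{eq:twist}
\Hom^*(E,M) \otimes E \longrightarrow M \longrightarrow T_E(M).
\end{equation}
Call $E$ and $F$ {\em orthogonal} if $\Hom^*(E,F) = 0$; by Serre duality this is a symmetric relation. Twists along orthogonal objects commute, and twists along a chain of objects with one-dimensional Homs between neighbours generate a braid group. The chains given in \cite{st} come from special subvarieties. The result below requires nothing of $X$.

\begin{definition}
Let $\Gamma$ be a graph without loops or multiple edges. Its {\em right-angled Artin group} $G(\Gamma)$ has a generator $g_v$ for each vertex, and a relation $g_vg_w = g_wg_v$ for each pair of vertices which are {\em not} adjacent.
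\end{definition}

This is the convention of Dynkin diagrams, opposite to the one usual in group theory.

\begin{theorem} \label{th:main}
Let $\Gamma$ be any finite or countable graph.

{\rm (a)} There are spherical objects $A_v \in D^b(X)$, indexed by the vertices, such that $g_v \mapsto T_{A_v}^2$ defines an injective homomorphism $G(\Gamma) \to \Auteq(D^b(X))$. Two different objects $A_v,A_w$ are orthogonal if and only if $v,w$ are not adjacent.

{\rm (b)} There is an embedding of $G(\Gamma)$ in $\Auteq(D^b(X))$ whose image acts trivially on the Grothendieck group $K(X)$ and on $H^*(X;\Q)$.
\end{theorem}

\begin{cor} \label{th:consequences}
For every $X$, the group $\Auteq(D^b(X))$ has the following properties.

{\rm (a)} It has no faithful finite-dimensional representation over any field.

{\rm (b)} It has no properly discontinuous action on a contractible manifold of finite dimension.

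{\rm (c)} It contains a finite index subgroup of every finitely generated Coxeter group, and of the fundamental group of every closed hyperbolic $3$-manifold.

{\rm (d)} It has finitely generated subgroups $H \subset H'$ such that no algorithm decides whether a word in the generators of $H'$ lies in $H$.
\end{cor}

The group-theoretic half of the proof is a general statement. By a {\em simple collection} we mean a family of spherical objects $E_i$ such that, for $i \neq j$, $\Hom^*(E_i,E_j)$ is concentrated in degrees $1$ and $2$. Its {\em graph} has an edge joining $i \neq j$ whenever $E_i,E_j$ are not orthogonal.

\begin{theorem} \label{th:squares}
For a simple collection with graph $\Gamma$, the homomorphism $\rho: G(\Gamma) \to \Auteq(D^b(X))$, $\rho(g_i) = T_{E_i}^2$, is injective. More precisely, for each $g \neq 1$ there is an $i$ with $\rho(g)(E_i) \not\cong E_i$.
\end{theorem}

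Nothing is assumed here about the dimensions of the Hom spaces, or about their products and Massey products. This matters because we do not know those products in the situation where the theorem is used.

\subsection{Earlier work and mirror symmetry}

Kontsevich's mirror conjecture \cite{kontsevich} suggests comparing $\Auteq(D^b(X))$ with the symplectic mapping class group of a mirror manifold, with spherical twists in the role of Dehn twists. This was the motivation for \cite{st}. In lower dimensions, and for tori, the group is closely tied to a finite-dimensional moduli space. Orlov \cite{orlov} described it for abelian varieties. For $K3$ surfaces Bridgeland \cite{bridgeland} conjectured a description in terms of the fundamental group of a hyperplane complement. This was proved in Picard rank one by Bayer and Bridgeland \cite{bb}, and Fan, Lee and Li \cite{fll} have announced that the distinguished component of the space of stability conditions is always contractible. Corollary \ref{th:consequences}(b) shows that for no Calabi-Yau threefold is the group the fundamental group of an aspherical orbifold.

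The faithfulness theorem of \cite{st} was extended to $ADE$ diagrams by Brav and Thomas \cite{brav-thomas} and by Nordskova and Volkov \cite{nv}. Keating \cite{keating} gave a criterion for two twists to generate a free group. These results start from a given configuration, and do not produce one. On particular threefolds, such as general quintics, rigid rational curves provide spherical objects; Ouchi and Yoshida \cite{oy} use them to show that spaces of stability conditions are disconnected. Our construction uses no rational curves.

The models for Theorem \ref{th:squares} are the solution of Tits' conjecture by Crisp and Paris \cite{cp}, and Koberda's theorem on powers of mapping classes of a surface \cite{koberda}. We borrow the ping-pong scheme of the latter. Our winding numbers imitate annular subsurface projections, and Lemma \ref{th:transfer} plays the part of Behrstock's inequality \cite{behrstock}. On the geometric side the essential input is Voisin's infinitesimal theorem on Noether-Lefschetz loci \cite{voisin}. The rigid sheaves which it yields are known in physics as flux vacua of D4-branes \cite{dm}. What we add is control over the Homs between them.

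Theorem \ref{th:main} falls short of determining $\Auteq(D^b(X))$: it constructs subgroups, and says nothing about generators for the whole group. Nor do we claim that our objects are mirror to Lagrangian spheres, or that the actions come from symplectic automorphisms.

\subsection{Plan of the paper}

Section \ref{sec:orthogonal} produces an unlimited supply of mutually orthogonal spherical sheaves, each a line bundle on a surface. Two of them are orthogonal when a certain line bundle on the intersection curve lies off the theta divisor, and a monodromy argument shows that this can always be achieved. In section \ref{sec:configurations} we join such sheaves, three at a time, at points where their supports meet. This gives simple collections whose graphs contract to any prescribed graph. Section \ref{sec:faithfulness} proves Theorem \ref{th:squares} and then the remaining results.

\section{Orthogonal spherical sheaves\label{sec:orthogonal}}

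\subsection{Noether-Lefschetz surfaces}

We use Lefschetz theory and variations of Hodge structure as presented in \cite{voisin-book}. Let $L$ be very ample and $S \in |L|$ a smooth surface. Then $\omega_S \cong L|S$ and $H^1(S,\O_S) = 0$. The tangent space of $|L|$ at $S$ is $H^0(S,L)$, which is dual to $H^2(S,\O_S)$. Let
\[
V = \ker\big(H^2(S;\R) \longrightarrow H^4(X;\R)\big)
\]
be the vanishing cohomology, $V_\Z$ its lattice of integral classes, and $V^{1,1} \subset V$ the subspace of classes of type $(1,1)$. Since $H^2(X,\O_X) = 0$, the complexification of $V$ contains $H^{2,0}(S)$. For $\lambda \in V^{1,1}$, cup product with the Kodaira-Spencer class gives a map
\[
\mu_\lambda: H^0(S,L) \longrightarrow H^2(S,\O_S),
\]
which is the derivative of the $(0,2)$-part of $\lambda$ as $S$ moves.

\begin{theorem}[Voisin \cite{voisin}] \label{th:voisin}
There is a very ample $H$ such that, for $L = H^{\otimes n}$ with $n \gg 0$ and for a general $S \in |L|$, the map $\mu_\lambda$ is an isomorphism for some $\lambda \in V^{1,1}$.
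\end{theorem}

This is the main step in Voisin's proof of the integral Hodge conjecture for $X$. She proves surjectivity for a complex class $\lambda$. The statement above follows because source and target have equal dimension and $\det \mu_\lambda$ is a polynomial in $\lambda$. We fix such an $L$, with $n \geq 3$, for the rest of the paper.

\begin{definition}
A {\em basic sheaf} is the direct image on $X$ of a line bundle $M$ on a smooth $S \in |L|$, such that $\lambda = c_1(M)$ lies in $V$ and $\mu_\lambda$ is an isomorphism.
\end{definition}

\begin{lemma}
Basic sheaves are spherical.
\end{lemma}

\proof Let $F$ be one. Clearly $\Hom(F,F) = \C$, so by Serre duality it is enough to show that every first order deformation of $F$ is trivial. Locally $F = \O_X/(f)$, and a flat deformation over $\C[t]/t^2$ is locally the quotient by an element $f + tf'$. It is therefore a line bundle on the embedded deformation of $S$ given by some $u \in H^0(S,L)$. The obstruction to extending $M$ to that deformation is $\mu_\lambda(u)$, so $u = 0$. Finally, $M$ does not deform on $S$ because $H^1(S,\O_S) = 0$. \qed

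The rest of this section proves the following.

\begin{prop} \label{th:orthogonal}
Let $F_1,\dots,F_k$, $k \geq 0$, be basic sheaves whose supports $S_1,\dots,S_k$ form a simple normal crossing divisor. Then every nonempty Zariski open subset of $|L|$ contains the support of a basic sheaf orthogonal to all the $F_j$.
\end{prop}

\subsection{Monodromy of relative cohomology}

Let $U \subset |L|$ be the Zariski open set of those smooth $S$ for which $S + S_1 + \dots + S_k$ has simple normal crossings. For $S \in U$ set $C_j = S \cap S_j$. Let $C$ be the disjoint union of these smooth curves, and $\nu: C \to S$ the obvious map. We write $H^*(S,C;\R)$ for the hypercohomology of the complex $\R_S \to \nu_*\R_C$, and similarly with coefficients $\Z$ or $\O$.

A class in $V$ has degree zero on each $C_j$. Hence the preimage $K \subset H^2(S,C;\R)$ of $V$ fits into an exact sequence of local systems on $U$,
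\begin{equation} \label{eq:extension}
0 \longrightarrow H^1(C;\R) \longrightarrow K \longrightarrow V \longrightarrow 0.
\end{equation}
By Lefschetz theory $V$ is irreducible. Moreover, since $H^1(S_j;\R) = 0$, the space $H^1(C_j;\R)$ is spanned by the monodromy orbit of any vanishing cycle. These facts remain true over $U$, because removing a proper subvariety from a smooth base does not change the monodromy group.

\begin{lemma} \label{th:monodromy}
A local subsystem $K' \subset K$ which maps onto $V$ is equal to $K$.
\end{lemma}

\proof Suppose that $S$ degenerates to a surface with one node, which lies on none of the $S_j$, and that the normal crossing condition persists away from the node. The vanishing sphere $\delta \subset S \setminus \nu(C)$ defines a compactly supported cohomology class, hence an element $\tilde\delta \in K$. The Picard-Lefschetz transformation acts on $K$ by $x \mapsto x + (x \cdot \delta)\tilde\delta$. As $\delta \cdot \delta = -2$ and $K'$ maps onto $V$, there is an $x \in K'$ with $x \cdot \delta \neq 0$. Thus $\tilde\delta \in K'$.

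Now fix $j$, and a point $p \in S_j$ on none of the other given surfaces. Let $f$ be a general section of $L$ vanishing to second order at $p$. Because $n \geq 3$, its Hessian at $p$ is nondegenerate both on $X$ and on $S_j$, and by Bertini's theorem its zero set satisfies the normal crossing condition away from $p$. Let $x$ be a local equation of $S_j$. Deform $f$ by small multiples of two sections with $1$-jets $1$ and $x$ at $p$. By the Morse lemma with parameters and the preparation theorem, the resulting family of surfaces has the form
\[
y^2 + z^2 + (x-x_1)(x-x_2) = 0, \qquad S_j = \{x = 0\},
\]
near $p$, where $\{x_1,x_2\}$ ranges over all unordered pairs of small complex numbers. (This is the unfolding of Arnold's boundary singularity $B_2$ \cite{arnold}.) The surface belongs to $U$ when $x_1,x_2,0$ are distinct.

Projection to the $x$-plane is a conic fibration with singular fibres over $x_1,x_2$. Over an arc from $x_1$ to $x_2$ avoiding $0$, the vanishing circles of the conics sweep out a sphere. It is the vanishing sphere of a degeneration of the kind considered above, obtained by moving $x_1$ along the arc to $x_2$. Take two such arcs which together encircle $0$. With suitable orientations, the difference of their spheres is homologous in $S \setminus \nu(C)$ to the torus lying over a small loop around $0$. This torus is the tube over the vanishing circle $c$ in the conic $\{x=0\} \subset C_j$. Its class in $K$ is therefore, up to sign, the image under \eqref{eq:extension} of the Poincar\'e dual of $c$.

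So $K'$ contains a vanishing cycle of $C_j$, and hence all of $H^1(C_j;\R)$. Since $j$ was arbitrary, $K' = K$. \qed

\subsection{Restricting line bundles to the curves}

Choose $S$ in $U$ and in the open set prescribed in Proposition \ref{th:orthogonal}, together with a class $\lambda$ as in Theorem \ref{th:voisin}. Trivialise all local systems over a small ball $B$ around $S$ contained in both open sets. The spaces $V^{1,1}_s$, $s \in B$, form a real analytic vector bundle whose total space has the same dimension as $V$. Its projection to $V$ is a local diffeomorphism exactly where $\mu_\lambda$ is an isomorphism (this is Green's criterion, see \cite{voisin-book}). We therefore get an open convex cone $\Omega \subset V$ and a real analytic map $\sigma: \Omega \to B$, constant on rays, with the following properties: each $\lambda \in \Omega$ is of type $(1,1)$ on the surface $\sigma(\lambda)$; the map $\mu_\lambda$ is an isomorphism there; and the pairs $(\sigma(\lambda),\lambda)$ fill an open subset of the bundle $V^{1,1}$.

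There is an exact sequence
\[
0 \longrightarrow H^1(C,\O_C) \longrightarrow H^2(S,C;\O) \longrightarrow H^2(S,\O_S) \longrightarrow 0,
\]
and $H^1(C;\R) \to H^1(C,\O_C)$ is an isomorphism. Hence the kernels $K^{1,1}$ of the maps $K \to H^2(S,C;\O)$ form a real analytic subbundle of $K$ over $U$, which projects isomorphically to $V^{1,1}$. Fix a lift $\iota: V_\Z \to H^2(S,C;\Z)$ and extend it linearly to $V$. There is then a unique map
\[
\theta: \Omega \longrightarrow H^1(C;\R) \quad \text{such that} \quad
\iota(\lambda) - \theta(\lambda) \in K^{1,1}_{\sigma(\lambda)}.
\]
It is real analytic and homogeneous of degree one.

For $\lambda \in \Omega \cap V_\Z$, let $M_\lambda$ be the line bundle on the surface $\sigma(\lambda)$ whose integral Chern class is the image of $\iota(\lambda)$. It defines a basic sheaf $F_\lambda$. Under the identification $\Pic^0(C) = H^1(C;\R/\Z)$ one has
\begin{equation} \label{eq:restriction}
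[\nu^*M_\lambda] = -\theta(\lambda) \bmod \Z.
\end{equation}
Indeed, write the transition functions of $M_\lambda$ as $\exp(2\pi i h)$ for a \v{C}ech cochain $h$. Then $\iota(\lambda)$ is represented by a pair $(\partial h, e)$, where $e$ is an integral cochain on $C$ with $\partial e = \nu^*\partial h$. With coefficients in $\O$ this is cohomologous to $(0,e-\nu^*h)$, whereas $\nu^*M_\lambda$ is given by the cocycle $\nu^*h - e$.

\begin{lemma} \label{th:nonlinear}
If $\xi$ is a nonzero linear form on $H^1(C;\R)$, then $\xi \circ \theta$ is not the restriction of a linear form on $V$.
\end{lemma}

\proof Suppose that $\xi \circ \theta = \eta$ is linear. Extend $\xi$ to a form $\tilde\xi$ on $K$ by requiring $\tilde\xi \circ \iota = \eta$. Then $\tilde\xi$ kills all the elements $\iota(\lambda) - \theta(\lambda)$, so it vanishes on an open subset of the bundle $K^{1,1}$. By analytic continuation, its flat extension to the universal cover of $U$ vanishes on all of $K^{1,1}$. Thus $\tilde\xi$ kills the local subsystem $K'$ spanned by the parallel transports of the fibres of $K^{1,1}$. The image of $K'$ in $V$ is nonzero, hence equal to $V$. Lemma \ref{th:monodromy} gives $\tilde\xi = 0$, a contradiction. \qed

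\begin{lemma} \label{th:dense}
For some $s_0 \in B$, the closure of the set of pairs $(\sigma(\lambda),\theta(\lambda) \bmod \Z)$, $\lambda \in \Omega \cap V_\Z$, contains $\{s_0\} \times H^1(C;\R/\Z)$.
\end{lemma}

\proof Let $\xi \neq 0$ and $\eta$ be integral linear forms on $H^1(C;\R)$ and $V$. By Lemma \ref{th:nonlinear} and homogeneity, the equation $\xi \circ d\theta_\lambda = \eta$ defines a proper analytic subset of $\Omega$. Choose $\lambda_0$ outside these countably many subsets, and set $s_0 = \sigma(\lambda_0)$. By Kronecker's theorem, $d\theta_{\lambda_0}(V_\Z)$ has dense image in the torus $H^1(C;\R/\Z)$.

For $r = 1,2,\dots$ take $\lambda_r \in V_\Z$ at bounded distance from $r\lambda_0$. After passing to a subsequence, $\theta(\lambda_r)$ converges in the torus to some $t$. Fix $u \in V_\Z$. For large $r$ the point $\lambda_r + u$ lies in $\Omega$. Since $\sigma$ and $d\theta$ are constant on rays,
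\[
\sigma(\lambda_r + u) \longrightarrow s_0, \qquad
\theta(\lambda_r + u) - \theta(\lambda_r) \longrightarrow d\theta_{\lambda_0}(u).
\]
So the closure contains $(s_0, t + d\theta_{\lambda_0}(u))$ for every $u$. \qed

\proof[Proof of Proposition \ref{th:orthogonal}] Let $M_j$ be the line bundle on $S_j$ which defines $F_j$. Duality for the divisor $S_j$ and transversality give
\[
\Hom^r(F_j,F_\lambda) \cong H^{r-1}(C_j, M_j^{-1} \otimes M_\lambda \otimes L).
\]
Both $M_j$ and $M_\lambda$ have degree zero on $C_j$, and $\omega_{C_j} \cong L^2|C_j$. The line bundle on the right therefore has degree $g(C_j) - 1$, and its cohomology vanishes unless $M_\lambda|C_j$ lies on a certain translate of the theta divisor. By semicontinuity, vanishing for all $j$ defines an open subset of $B \times H^1(C;\R/\Z)$, and this subset meets the fibre over $s_0$. By \eqref{eq:restriction} and Lemma \ref{th:dense}, some $F_\lambda$ is orthogonal to all the $F_j$. \qed

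\section{Configurations\label{sec:configurations}}

\subsection{Joining three sheaves at a point}

Let $F_1,F_2,F_3$ be mutually orthogonal basic sheaves whose supports $S_1,S_2,S_3$ meet transversally at a point $p$. Set $F = F_1 \oplus F_2 \oplus F_3$ and choose surjections $F_a \to \O_p$. We define a sheaf $J$, called a {\em joint} with constituents $F_1,F_2,F_3$, by
\begin{equation} \label{eq:joint}
0 \longrightarrow J \longrightarrow F \longrightarrow \O_p \longrightarrow 0.
\end{equation}

\begin{lemma} \label{th:joint}
{\rm (a)} $\Hom^r(J,F_a)$ is one-dimensional for $r = 0,1$ and zero otherwise.

{\rm (b)} $J$ is spherical.

{\rm (c)} For each $a$ there is a nonzero $u \in H^0(S_a,L)$ with the following property. Let $q \in S_a$ be a point on neither of the other two surfaces. Then the map $\Hom^r(J,F_a) \to \Hom^r(J,\O_q)$ induced by a surjection $F_a \to \O_q$ is an isomorphism for $r \neq 1$, and also for $r = 1$ if $u(q) \neq 0$.
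\end{lemma}

\proof (a) $\Hom^*(F_a,F)$ has one generator in each of the degrees $0$ and $3$, and $\Hom^*(F_a,\O_p)$ has one in each of the degrees $0$ and $1$. The map between them is an isomorphism in degree $0$. So $\Hom^*(F_a,J)$ has one generator in each of the degrees $2$ and $3$. Now apply Serre duality.

(b) The map $T_pX = \Hom^1(\O_p,\O_p) \to \Hom^1(F_a,\O_p)$ has kernel $T_pS_a$. By transversality,
\begin{equation} \label{eq:transverse}
\Hom^1(\O_p,\O_p) \longrightarrow \Hom^1(F,\O_p)
\end{equation}
is an isomorphism. It follows that $\Hom(J,\O_p)$ is a two-dimensional quotient of $\Hom(F,\O_p) \cong \Hom(F,F) \cong \C^3$. Thus $\Hom(J,F) \to \Hom(J,\O_p)$ is onto, with one-dimensional kernel. Next, the boundary map $\Hom^1(J,F) \to \Hom^2(\O_p,F)$ is injective because $\Hom^1(F,F) = 0$. The map $\Hom^2(\O_p,F) \to \Hom^2(\O_p,\O_p)$ is an isomorphism, being Serre dual to \eqref{eq:transverse}. Their composite factors through $\Hom^1(J,F) \to \Hom^1(J,\O_p)$, which is therefore injective. The long exact sequence of \eqref{eq:joint} now gives $\Hom(J,J) = \C$ and $\Hom^1(J,J) = 0$.

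(c) Near $q$ the projection $J \to F_a$ is an isomorphism, which settles all degrees except $r = 1$. Let $I = \ker(F_a \to \O_p)$. This is a subsheaf of $J$, and $J/I$ is the sum of the other two constituents. Hence $\Hom^1(J,F_a) \cong \Hom^1(I,F_a)$. Represent a generator by a nonsplit extension
\[
0 \longrightarrow F_a \longrightarrow \tilde I \longrightarrow I \longrightarrow 0.
\]
Multiplication on $\tilde I$ by the equation $f$ of $S_a$ induces a map $I \otimes L^{-1} \to F_a$. It extends over $p$, and so is given by a section $u \in H^0(S_a,L)$. If $u$ were zero, the extension would be one of $\O_{S_a}$-modules. But
\[
\Ext^1_{S_a}(I,F_a) \cong H^1(S_a, \mathfrak{m}_p \otimes \omega_{S_a})^\vee = 0,
\]
since $\omega_{S_a}$ has no base points and $H^1(S_a,\omega_{S_a}) = 0$. So $u \neq 0$. If $u(q) \neq 0$, then $f$ does not annihilate the pushout of $\tilde I$ along $F_a \to \O_q$. That extension is therefore nonsplit, which proves the claim. \qed

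\begin{lemma} \label{th:two-joints}
Take a family of mutually orthogonal basic sheaves whose supports have simple normal crossings, and let $J,J'$ be joints formed from it at points $p,p'$.

{\rm (a)} $J$ is orthogonal to every member of the family other than its constituents. If $J$ and $J'$ have no common constituent, they are orthogonal.

{\rm (b)} If they have exactly one common constituent $F_a$, then $\Hom^*(J,J')$ is concentrated in degrees $1$ and $2$. It vanishes if $u(p') \neq 0$, where $u$ is the section associated to $J$ and $F_a$ in Lemma \ref{th:joint}.
\end{lemma}

\proof No point lies on four of the supports, so (a) follows from \eqref{eq:joint}. For (b), apply $\Hom^*(J,-)$ to the sequence which defines $J'$. By (a) this gives an exact triangle $\Hom^*(J,J') \to \Hom^*(J,F_a) \to \Hom^*(J,\O_{p'})$, and Lemma \ref{th:joint}(c) applies. \qed

\subsection{Realising a graph}

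\begin{prop} \label{th:realise}
Let $\Gamma$ be a finite or countable graph. Then $D^b(X)$ contains a simple collection whose graph $\Gamma'$ is obtained from $\Gamma$ by replacing each edge $e = \{v,w\}$ with a path $v,e',e,e'',w$, and possibly adding edges of the form $\{e',e''\}$. The Euler form $\chi$ vanishes on all pairs of members of this collection.
\end{prop}

\proof List the vertices and edges of $\Gamma$ in a single sequence, with each edge after its endpoints. We go through the list, and use Proposition \ref{th:orthogonal} to choose basic sheaves one at a time. Each is taken orthogonal to all earlier ones, and such that the supports keep simple normal crossings. For a vertex $v$ choose one sheaf $F_v$. For an edge $e = \{v,w\}$ choose three sheaves $F_e,F_e',F_e''$. Three members of $|L|$ always meet, so we can form joints
\[
J_e' \text{ with constituents } F_v,F_e,F_e', \qquad
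J_e'' \text{ with constituents } F_w,F_e,F_e''.
\]
We can also arrange that these are orthogonal to the joints belonging to earlier edges. By Lemma \ref{th:two-joints}, it is enough that the two new points should avoid a certain curve, the union of the zero sets of finitely many sections $u$ on the supports of $F_v$ and $F_w$. Choose the support of $F_e$ to meet this curve in finitely many points, and the supports of $F_e',F_e''$ to miss those points. These are nonempty Zariski open conditions.

The collection consists of all the objects $F_v$, $F_e$, $J_e'[1]$, $J_e''[1]$. By Lemma \ref{th:joint} they are spherical, and the Homs between a shifted joint and one of its constituents are nonzero precisely in degrees $1$ and $2$. By Lemma \ref{th:two-joints} all other pairs are orthogonal, except perhaps $J_e'[1],J_e''[1]$, whose Homs lie in degrees $1$ and $2$. Finally, all the classes in $K(X)$ are combinations of points and of mutually orthogonal basic sheaves, and $\chi$ vanishes on the span of these. \qed

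\section{Faithfulness\label{sec:faithfulness}}

\subsection{Adjoining test objects}

We turn to Theorem \ref{th:squares}. The homomorphism $\rho$ exists by \cite[Proposition 2.12]{st}. An element of $G(\Gamma)$ involves only finitely many generators, so we may assume that the collection is finite, say $E_1,\dots,E_m$. An isolated vertex $i$ contributes a direct factor $\Z$ to $G(\Gamma)$. That factor is detected by the action on $E_i$, because $T_{E_i}(E_i) \cong E_i[-2]$ and the other twists fix $E_i$. So we may also assume that $\Gamma$ has no isolated vertices.

It would be convenient to have, for each $i$, an object which meets $E_i$ once and is orthogonal to everything else. There may be none in $D^b(X)$, so we adjoin such objects formally. For $A_\infty$-categories, twisted complexes and twist functors on them, we refer to \cite[sections 1--5]{seidel-book}. Let $\cA$ be a minimal strictly unital $A_\infty$-model for the full subcategory with objects $E_1,\dots,E_m$ in a dg enhancement of $D^b(X)$. Its morphisms lie in degrees $0$ to $3$, and those of degree $0$ are multiples of the identities. Let $\epsilon_i$ be a generator of $\hom^3(E_i,E_i)$.

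Define $\cB \supset \cA$ by adding objects $Z_1,\dots,Z_m$, their strict identities, and morphisms
\[
y_i: E_i \to Z_i \text{ of degree } 1, \qquad y_i^*: Z_i \to E_i \text{ of degree } 2.
\]
These, with the morphisms of $\cA$, span all morphisms of $\cB$. Set $m_2(y_i^*,y_i) = \epsilon_i$. Every other product of morphisms of positive degree which involves some $y_i$ or $y_i^*$ is declared to be zero.

\begin{lemma}
$\cB$ is an $A_\infty$-category.
\end{lemma}

\proof By strict unitality it is enough to check the relations whose inputs have positive degree and include some $y_i$ or $y_i^*$. Every term of such a relation vanishes. To see this, note that the inner product of a nonzero term must be either a product in $\cA$, which has degree $\geq 2$, or else $m_2(y_i^*,y_i)$. In the first case the outer product has both a new morphism and a positive degree morphism of $\cA$ among its arguments, so it is zero by definition. In the second case the outer product $m_d$, $d \geq 2$, has degree at least $3 + (d-1) + (2-d) = 4$. \qed

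Let $\cT = H^0(\mathrm{Tw}\,\cB)$. From now on a morphism means a homogeneous element of $\Hom^*$ of any degree, and we write $H_i(M) = \Hom^*(E_i,M)$. The composition
\begin{equation} \label{eq:pairing}
\Hom^{3-*}(M,E_i) \otimes H_i(M) \longrightarrow \C\epsilon_i
\end{equation}
is a perfect pairing when $M$ is one of the $E_j$ or $Z_j$, and hence for all $M \in \cT$ by the Five Lemma. So $E_i$ is spherical in $\cT$, and its twist $T_i$ is a self-equivalence of $\cT$. The subcategory generated by the $E_i$ embeds fully faithfully both in $\cT$ and in $D^b(X)$. On its objects the twists and their inverses agree in the two categories, up to isomorphism, since they are given by cones of evaluation and coevaluation maps. We may therefore prove Theorem \ref{th:squares} in $\cT$.

\subsection{Winding numbers}

For $b \in \Z$ put $Z_i^b = T_i^b(Z_i)$. As $T_i(E_i) \cong E_i[-2]$, the space $H_i(Z_i^b)$ is spanned by one element $x_b$, of degree $2b+1$. The triangles \eqref{eq:twist} take the form
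\begin{equation} \label{eq:chain}
E_i[-2b-1] \xrightarrow{\;x_b\;} Z_i^b \longrightarrow Z_i^{b+1} \xrightarrow{\;p_{b+1}\;} E_i[-2b].
\end{equation}
The map $x_b$ is not split injective, because $H_i(E_i)$ is two-dimensional. Hence all the $p_b$ are nonzero. By \eqref{eq:pairing}, $p_b$ spans $\Hom^*(Z_i^b,E_i)$ and $p_bx_b$ is a nonzero multiple of $\epsilon_i$.

\begin{lemma} \label{th:degrees}
Let $j$ be adjacent to $i$. Then $H_j(x_b) \neq 0$ if and only if $b < 0$, and $H_j(p_b) \neq 0$ if and only if $b > 0$.
\end{lemma}

\proof We have $H_j(Z_i^0) = 0$, while $H_j(E_i)$ is nonzero and lies in degrees $1$ and $2$. Induction using \eqref{eq:chain} shows that $H_j(Z_i^b)$ lies in degrees $\leq 2b$ for $b \geq 0$, and in degrees $\geq 2b+2$ for $b \leq 0$. The image of $H_j(x_b)$ lies in degrees $\geq 2b+2$, so it vanishes for $b \geq 0$. The morphism $p_b$ has degree $2-2b$, so for $b \leq 0$ the image of $H_j(p_b)$ lies in degrees $\geq 4$ of $H_j(E_i)$, and vanishes. The remaining assertions follow because the image of $H_j(p_{b+1})$ is the kernel of $H_j(x_b)$. \qed

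\begin{definition}
An integer $a$ is a {\em winding number} of $M \in \cT$ around $E_i$ if there are morphisms
\[
Z_i^{a-1} \xrightarrow{\;\alpha\;} M \xrightarrow{\;\beta\;} Z_i^{a+1}
\quad \text{with} \quad H_i(\beta\alpha) \neq 0.
\]
The set of these integers is denoted by $W_i(M)$.
\end{definition}

Clearly $W_i(M \oplus M') = W_i(M) \cup W_i(M')$. Applying twists to $\alpha$ and $\beta$ shows that
\begin{equation} \label{eq:equivariance}
\begin{aligned}
W_i(T_i^n M) &= W_i(M) + n, \\
W_i(T_j^n M) &= W_i(M) \quad \text{if $j \neq i$ is not adjacent to $i$.}
\end{aligned}
\end{equation}
For the second equation, observe that $E_i$ and all the $Z_i^b$ are orthogonal to $E_j$, and so are fixed by $T_j$.

\begin{lemma} \label{th:zero}
Let $\psi: N \to N'$ be a morphism with $H_i(\psi) \neq 0$, and suppose that $\Hom^*(Z_i,N) = \Hom^*(N',Z_i) = 0$. If $\psi$ factors through $M$, then $0 \in W_i(M)$.
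\end{lemma}

\proof By \eqref{eq:pairing} there are $x: E_i \to N$ and $x': N' \to E_i$ with $x'\psi x \neq 0$. The assumptions give $xp_0 = 0$ and $x_0x' = 0$. From \eqref{eq:chain} with $b = -1$ and $b = 0$ we obtain factorisations $x = \alpha x_{-1}$ and $x' = p_1\beta$, where $\alpha: Z_i^{-1} \to N$ and $\beta: N' \to Z_i^1$. Then $\beta\psi\alpha$ factors through $M$ and does not kill $x_{-1}$. \qed

\begin{lemma} \label{th:transfer}
Let $j$ be adjacent to $i$. If $W_i(M)$ contains an integer $a$ with $|a| \geq 2$, then $0 \in W_j(M)$.
\end{lemma}

\proof Let $\psi: Z_i^{a-1} \to Z_i^{a+1}$ factor through $M$, with $H_i(\psi) \neq 0$. Then $\psi x_{a-1}$ is a nonzero multiple of $x_{a+1}$. Consequently $p_{a+1}\psi$ is a nonzero multiple of $p_{a-1}$. By Lemma \ref{th:degrees}, $H_j(x_{a+1}) \neq 0$ if $a \leq -2$, and $H_j(p_{a-1}) \neq 0$ if $a \geq 2$. In both cases $H_j(\psi) \neq 0$. The objects $Z_i^{a \pm 1}$ are built from $Z_i$ and $E_i$, so they have no nonzero morphisms to or from $Z_j$. Now apply Lemma \ref{th:zero} with $j$ in place of $i$. \qed

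\begin{lemma} \label{th:base}
The object $E = E_1 \oplus \dots \oplus E_m$ has $W_i(E) = \{0\}$ for all $i$.
\end{lemma}

\proof If $j \neq i$ is not adjacent to $i$, then $H_i(E_j) = 0$ and $W_i(E_j)$ is empty. The set $W_i(E_i)$ is empty too: a composite through $E_i$ is a multiple of $x_{a+1}p_{a-1}$, and $x_{a+1}\epsilon_i = 0$ for degree reasons.

Now let $j$ be adjacent to $i$; there is at least one such $j$. Lemma \ref{th:zero}, applied to the identity of $E_j$, shows that $0 \in W_i(E_j)$. Conversely, let $a \in W_i(E_j)$, with morphisms $\alpha,\beta$ as in the definition. Since $\alpha x_{a-1}: E_i \to E_j$ is nonzero, the pairing \eqref{eq:pairing} for $E_j$ shows that $H_j(x_{a-1}) \neq 0$. Since $p_{a+1}\beta \neq 0$, we also have $H_j(p_{a+1}) \neq 0$. By Lemma \ref{th:degrees}, $a - 1 < 0 < a + 1$. \qed

\proof[Proof of Theorem \ref{th:squares}] Write $g \neq 1$ as $g_{i_l}^{n_l} \cdots g_{i_1}^{n_1}$ with $l$ minimal. Put $M_0 = E$ and $M_r = T_{i_r}^{2n_r}(M_{r-1})$. We show by induction that $2n_r \in W_{i_r}(M_r)$ for $1 \leq r \leq l$.

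Let $i = i_r$. Let $s < r$ be the largest index such that $i_s$ is adjacent to $i$, and put $s = 0$ if there is none. Then $0 \in W_i(M_s)$: for $s = 0$ this is Lemma \ref{th:base}, and otherwise it follows from the induction hypothesis and Lemma \ref{th:transfer}. For $s < t < r$ the vertex $i_t$ is not adjacent to $i$. Nor is it equal to $i$, since otherwise two factors of $g$ could be brought together, contradicting minimality. By \eqref{eq:equivariance} we get $0 \in W_i(M_{r-1})$, and then $2n_r \in W_i(M_r)$.

Thus $M_l = \rho(g)(E)$ has a nonzero winding number. By Lemma \ref{th:base} it is not isomorphic to $E$, so $\rho(g)$ moves one of the $E_i$. \qed

\subsection{Conclusion}

We need one fact from group theory, stated here with our convention about edges.

\begin{theorem}[Kim \cite{kim}] \label{th:kim}
Let $\{a,b\}$ be an edge of a finite graph $\Delta$, and $\bar\Delta$ the graph obtained by contracting it and merging multiple edges. The homomorphism $G(\bar\Delta) \to G(\Delta)$ which sends the generator of the new vertex to $g_b^{-1}g_ag_b$, and each other generator to itself, is injective.
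\end{theorem}

\proof[Proof of Theorem \ref{th:main}] (a) Take the simple collection of Proposition \ref{th:realise}. By Theorem \ref{th:squares}, the squares of its twists give an embedding $\rho$ of $G(\Gamma')$. Number the vertices of $\Gamma$ by positive integers. For each vertex $w$, let $\Gamma'_w$ be the full subgraph of $\Gamma'$ spanned by $w$ and by the vertices $e',e,e''$ for all edges $e = \{v,w\}$ with $v < w$. These subgraphs are finite and connected, and they partition the vertices of $\Gamma'$. Two of them, $\Gamma'_v$ and $\Gamma'_w$, are joined by an edge exactly when $v$ and $w$ are adjacent in $\Gamma$.

Contract $\Gamma'_w$ to a point, one edge at a time. Theorem \ref{th:kim} produces an element $h_w \in G(\Gamma'_w)$, which is conjugate in that group to a standard generator. Apply the same theorem repeatedly to the full subgraph spanned by finitely many of the $\Gamma'_w$. This shows that $g_w \mapsto h_w$ is injective on the subgroup generated by any finite set of the $g_w$, and hence on $G(\Gamma)$.

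By \cite[Lemma 2.11]{st}, $\rho(h_w) = T_{A_w}^2$ for a spherical object $A_w$ in the triangulated subcategory generated by the objects belonging to $\Gamma'_w$. If $v \neq w$ are not adjacent, these subcategories are orthogonal. If they are adjacent, $T_{A_v}^2$ and $T_{A_w}^2$ do not commute, so $A_v$ and $A_w$ are not orthogonal.

(b) The twist $T_A$ acts on $K(X)$ by $y \mapsto y - \chi(A,y)[A]$, and on cohomology by the same formula with Mukai vectors. In the construction above $\chi(A_v,A_w) = 0$ for all $v,w$, so these transformations commute. Thus the commutator subgroup acts trivially.

Now apply (a) to the graph obtained from $\Gamma$ by replacing each vertex $v$ with two adjacent vertices $v_1,v_2$, and joining $v_k$ to $w_l$ for all $k,l$ whenever $v,w$ are adjacent. Its group is the graph product of the free groups $\langle g_{v_1},g_{v_2} \rangle$. By the normal form theorem for graph products \cite{green}, the commutators $[g_{v_1},g_{v_2}]$ generate a copy of $G(\Gamma)$. \qed

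\proof[Proof of Corollary \ref{th:consequences}] (a) Let $\Gamma$ consist of infinitely many disjoint edges $\{a_k,b_k\}$. The centralisers of the sets $\{g_{a_1},\dots,g_{a_k}\}$ form a strictly decreasing sequence. This cannot happen in a group of matrices, where centralisers are cut out by linear equations.

(b) The group contains $\Z^k$ for every $k$. A properly discontinuous action of $\Z^k$ is free, so a contractible manifold carrying one has dimension at least $k$.

(c) These groups have finite index subgroups which embed in right-angled Artin groups, by Haglund and Wise \cite{hw} and Agol \cite{agol}.

(d) Take for $H'$ the product of two free groups of rank two, and for $H$ a subgroup with unsolvable membership problem, as constructed by Mihailova \cite{mihailova}. \qed

\begin{thebibliography}{99}

\bibitem{agol} I.~Agol, \emph{The virtual Haken conjecture}, Doc. Math. \textbf{18} (2013), 1045--1087.

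\bibitem{arnold} V.~I.~Arnold, \emph{Critical points of functions on a manifold with boundary, the simple Lie groups $B_k$, $C_k$, $F_4$ and singularities of evolutes}, Russian Math. Surveys \textbf{33} (1978), no.~5, 99--116.

\bibitem{bb} A.~Bayer and T.~Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. \textbf{166} (2017), 75--124.

\bibitem{behrstock} J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006), 1523--1578.

\bibitem{brav-thomas} C.~Brav and H.~Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. \textbf{351} (2011), 1005--1017.

\bibitem{bridgeland} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. \textbf{141} (2008), 241--291.

\bibitem{cp} J.~Crisp and L.~Paris, \emph{The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group}, Invent. Math. \textbf{145} (2001), 19--36.

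\bibitem{dm} F.~Denef and G.~Moore, \emph{Split states, entropy enigmas, holes and halos}, J. High Energy Phys. (2011), no.~11, 129.

\bibitem{fll} Y.-W.~Fan, T.-J.~Lee and C.~Li, \emph{Contractibility of stability spaces of K3 categories I: A convexity criterion}, arXiv:2612.42107.

\bibitem{green} E.~R.~Green, \emph{Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem{hw} F.~Haglund and D.~Wise, \emph{Coxeter groups are virtually special}, Adv. Math. \textbf{224} (2010), 1890--1903.

\bibitem{keating} A.~Keating, \emph{Dehn twists and free subgroups of symplectic mapping class groups}, J. Topol. \textbf{7} (2014), 436--474.

\bibitem{kim} S.-h.~Kim, \emph{Co-contractions of graphs and right-angled Artin groups}, Algebr. Geom. Topol. \textbf{8} (2008), 849--868.

\bibitem{koberda} T.~Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. \textbf{22} (2012), 1541--1590.

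\bibitem{kontsevich} M.~Kontsevich, \emph{Homological algebra of mirror symmetry}, Proceedings of the ICM (Z\"urich, 1994), Birkh\"auser, 1995, 120--139.

\bibitem{mihailova} K.~A.~Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

\bibitem{nv} A.~Nordskova and Y.~Volkov, \emph{Faithful actions of braid groups by twists along ADE-configurations of spherical objects}, preprint, 2019.

\bibitem{orlov} D.~Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. \textbf{66} (2002), 569--594.

\bibitem{oy} G.~Ouchi and T.~Yoshida, \emph{Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions}, arXiv:2610.41344.

\bibitem{seidel-book} P.~Seidel, \emph{Fukaya categories and Picard-Lefschetz theory}, European Mathematical Society, 2008.

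\bibitem{st} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.

\bibitem{voisin-book} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem{voisin} C.~Voisin, \emph{On integral Hodge classes on uniruled or Calabi-Yau threefolds}, Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. \textbf{45}, Math. Soc. Japan, 2006, 43--73.

\end{thebibliography}

\end{document}
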